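# Near-optimal fewnomial bounds outside an exponentially small set

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a real polynomial system in $n$ variables with $T$ terms and arbitrary exponents. We prove that, after a small random rescaling of its coefficients, the sum of the Betti numbers of its positive zero set is $O_n\big((T\log^2T\,\log(T/\eta))^n\big)$ with probability $1-\eta$. The exponent $n$ is optimal. This gives polynomial bounds for all moments of the number of real zeros and of the Betti numbers of random fewnomial systems. For $n$ centered Gaussian equations with $t_1,\dots,t_n$ terms, the expected number of positive zeros is at most $C^nt_1\cdots t_n$. This is Kushnirenko's conjectured bound up to a factor exponential in $n$. For identically distributed equations we nearly halve the exponent, and we disprove a conjecture of Bürgisser.

## 1. Introduction

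Let $1\le q\le n$. In logarithmic coordinates on the positive orthant, a fewnomial system $f=(f_1,\dots,f_q)$ has the form
$$f_i(x)=\sum_{j\in J_i}c_j\,e^{\langle a_j,x\rangle},\qquad x\in\mathbb R^n .$$
The index sets $J_i$ are disjoint, $t_i=|J_i|\ge2$, and $T=\sum t_i$. The coefficients are real and nonzero. The exponents $a_j\in\mathbb R^n$ are distinct within each $J_i$ and otherwise arbitrary. We write $Z(f)\subset\mathbb R^n$ for the zero set and $b(\cdot)$ for the sum of the Betti numbers over a fixed field. For a finite set, $b$ is its cardinality.

### Previous results

Khovanskii [Kh] bounded $b(Z(f))$ independently of the exponents. For $q=n$ and $n+k+1$ distinct monomials, Bihan and Sottile [BS1] bounded the number of nondegenerate zeros by $\frac{e^2+3}{4}2^{\binom k2}n^k$. Wang and Wang [WW] recently lowered the constant to $3/2$. The bounds for Betti numbers [BS2] also grow like $2^{k^2/2}$. The best general lower bound is $\binom{n+k}{n}$ [Bi2, WW].

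The bound $\prod(t_i-1)$ attributed to Kushnirenko is false as stated [Ha]. Whether there is any polynomial bound for fixed $n$ is open even for $n=2$.

Shiffman and Zelditch [SZ] proposed to study Khovanskii's bounds on real zeros and Betti numbers statistically, including the variance. They suggested that extremal behavior "may only occur very rarely". Their paper treats expected distributions of complex zeros. For real zeros, $q=n$, and independent centered Gaussian coefficients, the following is known.

- If all equations have the same $t$ exponents and the same variances, then $\mathbb E\,\#Z\le2^{1-n}\binom tn$ (Bürgisser, Ergür and Tonelli-Cueto [BET]).
- For unit variances, $\mathbb E\,\#Z\le(2\pi)^{-n/2}V_0\prod(t_i-1)$, where $V_0$ is the number of vertices of the sum of the Newton polytopes (Bürgisser [Bü]). Bürgisser conjectured a bound $\kappa(n,V_0)\sqrt{t_1\cdots t_n}$, which holds for $n=1$ [JPSZ].
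- In general, $\mathbb E\,\#Z\le4^{-n}\prod t_i(t_i-1)$ (Ergür, Telek and Tonelli-Cueto [ETT]).

These are first-moment bounds for isolated zeros. For $n\ge2$ I know of no earlier polynomial bound for the variance, or for Betti numbers in positive dimension.

### New results

Throughout, $C$ denotes an absolute constant and $C_n$ a quantity bounded by $(2n)^{Cn}$. Both may change from line to line. Put
$$B(\delta)=\big(T\log^2T\cdot\log(T/\delta)\big)^n,\qquad0<\delta\le1 .$$
Split $f_i=f_i^+-f_i^-$ into its positive and negative terms. For $\tau\in\mathbb R^q$ let $f^\tau$ be the system $(f_i^+-e^{\tau_i}f_i^-)_i$.

**Theorem 1.** *For every fewnomial system $f$ and every $0<\delta\le1$:*

*(a) The set of $\tau\in[0,1]^q$ with $b(Z(f^\tau))>C_nB(\delta)$ has Lebesgue measure at most $\delta$.*

*(b) Let $Z_\delta(f)=\bigcup_{\|\tau\|_\infty\le\delta}Z(f^\tau)$. The map $H_*(Z(f))\to H_*(Z_\delta(f))$ has rank at most $C_nB(\delta)$.*

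No genericity is assumed. By (a), any number of isolated solutions that survives all relative perturbations of size $\varepsilon$ is at most $C_nB(\varepsilon)$. So a superpolynomial example, if one exists, requires superpolynomially many digits of precision.

Let $K\ge1$. Call a random coefficient vector *$K$-smooth* if multiplying any one coordinate by $e^s$ changes its law by at most $K|s|$ in total variation. Independent centered Gaussians with arbitrary variances are $1$-smooth. If any fixed coefficients are multiplied by independent uniform factors in $[1-\varepsilon,1+\varepsilon]$, with $\varepsilon\le\frac12$, the result is $\varepsilon^{-1}$-smooth.

**Theorem 2.** *If the coefficients are $K$-smooth, then for $0<\eta\le1$ and $p\ge1$,*
$$\mathbb P\big(b(Z(f))>C_nB(\eta/K)\big)\le\eta,\qquad\big(\mathbb E\,b(Z(f))^p\big)^{1/p}\le C_n\,p^nB(1/K).$$

For fixed $n$ and $K$, the probability that $b>T^{n+\varepsilon}$ is therefore at most $\exp(-T^{\varepsilon/n-o(1)})$. Exponentially large Betti numbers are doubly exponentially rare. The bounds are uniform in the exponents, so they also apply to the real versions of the ensembles with random spectra in [SZ].

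**Theorem 3.** *Let $q=n$, and let the coefficients be independent centered Gaussians with arbitrary positive variances. Then*
$$\mathbb E\,\#Z(f)\le1800^n\,t_1\cdots t_n .$$

The constant is not optimized. Section 7 shows that the exponents in Theorems 1–3 are optimal.

**Theorem 4.** *In Theorem 3, suppose all equations have the same $t$ exponents and the same variances.*

*(a) Then $\mathbb E\,\#Z(f)\le C_n\,t^{(n+1)/2}\log^{2n+1}t$. For odd $n$ the exponent $(n+1)/2$ is optimal.*

*(b) For $n=2$ and unit variances, there are supports with triangular convex hull and $\mathbb E\,\#Z(f)=\Omega(t\log t)$. Hence Bürgisser's conjecture is false.*

The worst-case question remains open. I do not show that the exceptional set in Theorem 1(a) is empty.

### Method and credit

The main step is Proposition 7. Uniformly in the exponents, a normalized fewnomial is close to a piecewise rational function of logarithmic degree with about $T^n$ pieces. The subdivision is an overlay of randomly sampled tropical hypersurfaces, in the spirit of shallow cuttings [Ma].

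Counting long bars of a barcode by polynomial approximation and Mayer–Vietoris is the method of Buhovsky et al. [B+], which builds on work of Yomdin. Low-degree approximation was used to prove tail bounds for dense polynomials in [DL]. Theorems 3 and 4(a) reduce the Kac–Rice integral to a tropical count by Clarkson–Shor sampling [CS].

## 2. Counting tropical vertices

A *list* is a finite indexed family of affine functions on $\mathbb R^n$. Given lists $A_1,\dots,A_m$, regarded as disjoint, let $I_k(x)$ be the set of members of $A_k$ that are maximal at $x$. Put $I(x)=\bigsqcup I_k(x)$, and consider the linear map
$$\Big\{\mu\in\mathbb R^{I(x)}:\sum_{\ell\in I_k(x)}\mu_\ell=0\ \text{ for all }k\Big\}\longrightarrow\mathbb R^n,\qquad\mu\mapsto\sum_\ell\mu_\ell\nabla\ell. \tag{1}$$
Call $x$ a *simple vertex* if (1) is an isomorphism. In that case $\sum_k(|I_k(x)|-1)=n$, and $I(x)$ determines $x$.

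**Lemma 5.**

*(i) Lists of total size $W$ have at most $(W+1)^n$ simple vertices.*

*(ii) If $m=n$, at most $\prod|A_k|$ simple vertices have $|I_k(x)|=2$ for all $k$.*

*(iii) Let a single list be partitioned into classes of sizes $s_0,\dots,s_n$. At most $2^{n+1}\sqrt{s_0\cdots s_n}$ simple vertices have one maximizer in each class.*

The proof adapts Seidel's argument for the upper bound theorem [Se]. A sharper form of (ii) is due to Bihan [Bi1].

*Proof.* Choose a generic $\nu\in\mathbb R^n$. Then $\langle\nu,\cdot\rangle$ separates the simple vertices. At each of them, the preimage $\mu$ of $\nu$ under (1) has no zero entry on any $I_k(x)$ of size at least two. Put $U^\pm(x)=\{\ell:\pm\mu_\ell>0\}$.

Suppose $U^+(x)=U^+(y)$. Using the vector $\mu$ attached to $x$,
$$\langle\nu,y-x\rangle=\sum_k\sum_{\ell\in I_k(x)}\mu_\ell\big(\ell(y)-\max A_k(y)\big)\ge0,$$
since the terms with $\mu_\ell>0$ vanish. By symmetry equality holds, so $x=y$. Thus $U^+$ is injective, and likewise $U^-$.

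Part (i) follows from $|U^+(x)|\le n$. In (ii), $U^+(x)$ consists of one member of each list. In (iii), fix the set $S$ of classes that meet $U^+(x)$. The other classes meet $U^-(x)$. The number of such vertices is at most $\min\big(\prod_{k\in S}s_k,\prod_{k\notin S}s_k\big)\le\sqrt{s_0\cdots s_n}$. ∎

## 3. Approximation independent of the exponents

For $j\in J_i$ put
$$\ell_j(x)=\langle a_j,x\rangle+\log|c_j|,\qquad\phi_i=\max_{l\in J_i}\ell_l,\qquad g_j=\phi_i-\ell_j\ge0 .$$
Thus $e^{-g_j}$ is the size of term $j$ relative to the largest term of its equation. We seek a subdivision on each piece of which every term is either negligible or has controlled oscillation.

**Lemma 6.** *Let $\Delta\subset\mathbb R^n$ be an $n$-simplex and $L\ge1$. There is a triangulation of $\Delta$ with at most $C_n(T\log^2T)^n$ simplices such that, for every simplex $\sigma$, every $j$, and $\lambda\in\{L,8L\}$,*
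$$\min_\sigma g_j\le\lambda\ \Longrightarrow\ \max_\sigma g_j\le8\lambda. \tag{2}$$
*There are also continuous functions $\psi_i$, affine on each simplex, with $\phi_i\le\psi_i\le\phi_i+1$.*

*Proof.* **Step 1: sampling.** Fix $i$ and write $J=J_i$, $t=t_i$. A *top set* is a nonempty set $\{l\in J:\ell_l(x)\ge s\}$ with $(x,s)\in\mathbb R^{n+1}$. Lowering $s$ slightly shows that each top set comes from an open cell of an arrangement of $t$ hyperplanes. So there are at most $(t+1)^{n+1}$ top sets.

Let $k\le t$ be a power of two. A *$k$-trial* consists of a set $R$ formed by $\lceil t/k\rceil$ independent uniform elements of $J$, and an independent uniform coloring of $J$ with $4k$ colors. For a top set $S$ and $j\in S$, the trial *serves* $(S,j)$ if $R$ meets $S$ and no other element of $S$ has the color of $j$.

If $k\le|S|<2k$, this has probability at least $(1-e^{-1})/2>1/4$. There are at most $(t+1)^{n+2}$ pairs $(S,j)$. By the union bound we can fix $O(n\log t)$ trials for each $k$ so that every pair is served.

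**Step 2: the lists.** For each trial and each $\lambda\in\{L,8L\}$, form the list
$$\{\ell_r+3\lambda\}_{r\in R}\cup\{\ell_l\}_{l\in J}, \tag{3}$$
and, for each color class $\Gamma$, the list
$$\{\ell_l+3\lambda\}_{l\in\Gamma}\cup\{\ell_r\}_{r\in R}. \tag{4}$$
For one trial and one $\lambda$, these have total size at most $3t+4k\lceil t/k\rceil\le11t$. Include also the list $\{\ell_l\}_{l\in J}$. Do all this for every $i$.

Now add to each member of each list its own generic constant in $(0,1)$. Let $\psi_i$ be the maximum of the perturbed list $\{\ell_l\}_{l\in J_i}$. Finally include the unperturbed list $\{0,-\beta_0,\dots,-\beta_n\}$, where the $\beta_k$ are the barycentric coordinates of $\Delta$. Its member $0$ is maximal exactly on $\Delta$. The total size of all lists is $W\le CnT\log^2T$.

**Step 3: counting simplices.** The map (1) is injective at every point. Indeed, a nonzero $\mu$ in its kernel gives the relation $\sum\mu_\ell\,\ell(0)=0$. The maximizers of the last list always form a proper subset of it, with affinely independent gradients. So the relation involves a perturbed member. There are finitely many possible sets $I(x)$, so generic constants exclude this.

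The domains of linearity of the sum of the maxima of all lists subdivide $\Delta$ into convex polytopes. On each polytope, every list has a member that is maximal throughout. A face with maximizer sets $I_k$ has codimension $\sum(|I_k|-1)$. All vertices are simple, so there are at most $(W+1)^n$ of them.

A complete flag at a vertex is obtained by deleting, one at a time, $n$ of the at most $2n$ members involved in ties. The barycentric subdivision therefore has at most $2^{n+1}(2n)^n(W+1)^n$ simplices. This is our triangulation.

**Step 4: proof of (2).** Let $x,y\in\sigma$ and $j\in J_i$ with $g_j(x)\le\lambda$. Take a trial serving $(S,j)$, where $S=\{l\in J_i:g_l(x)\le2\lambda\}$.

Since $R$ meets $S$, some shifted member of (3) exceeds $\phi_i(x)+\lambda$ at $x$. The unshifted members are below $\phi_i(x)+1$ there. Hence a shifted member is maximal throughout $\sigma$. So for some $r\in R$,
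$$\ell_r(y)+3\lambda+1\ge\phi_i(y).$$
Now take the list (4) for the color of $j$. At $x$, its member $\ell_j+3\lambda$ exceeds $\phi_i(x)+2\lambda$, while all other members are below $\phi_i(x)+\lambda+1$. It is therefore maximal throughout $\sigma$, and
$$\ell_j(y)+3\lambda+1\ge\ell_r(y).$$
Together these give $g_j(y)\le6\lambda+2\le8\lambda$. ∎

Put $\rho_i=f_i/(f_i^++f_i^-)$, so that $|\rho_i|\le1$.

**Proposition 7.** *For every $n$-simplex $\Delta$ and $0<\delta\le1$, there are a triangulation with at most $C_n(T\log^2T)^n$ simplices and continuous functions $P_i,Q_i$ on $\Delta$, polynomial of degree at most $C\log(T/\delta)$ on each simplex, such that $Q_i>0$ and $|\rho_i-P_i/Q_i|\le\delta$.*

*Proof.* Apply Lemma 6 with $L=\log(12T/\delta)$. For $j\in J_i$ put $u_j=\psi_i-\ell_j$. This is affine on each simplex, and $g_j\le u_j\le g_j+1$. Let $\chi_j$ equal $1$ at the vertices where $g_j\le8L$, equal $0$ at the other vertices, and be affine on each simplex. By (2), on any simplex $\sigma$:

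- if $\chi_j\not\equiv0$, then $0\le u_j\le65L$ on $\sigma$;
- if $\chi_j\not\equiv1$, then $u_j>L$ on $\sigma$.

Let $D=\lceil65e^2L\rceil$, and let $p$ be the Taylor polynomial of $e^{-u}$ at $0$ of degree $D-1$. On $[0,65L]$ its error is at most $(65L)^D/D!\le e^{-D}\le e^{-L}$. Hence, on all of $\Delta$,
$$|\chi_j\,p(u_j)-e^{-u_j}|\le\chi_je^{-L}+(1-\chi_j)e^{-L}=\frac{\delta}{12T}.$$
Define
$$P_i=\sum_{j\in J_i}\operatorname{sgn}(c_j)\,\chi_j\,p(u_j),\qquad Q_i=\sum_{j\in J_i}\chi_j\,p(u_j).$$
Let $Q_i^0=\sum_{j\in J_i}e^{-u_j}$, which is at least $1/e$. Then $|Q_i-Q_i^0|$ and $|P_i-\rho_iQ_i^0|$ are both at most $\delta/12$. So $Q_i>1/4$ and $|P_i-\rho_iQ_i|\le\delta/6$. ∎

## 4. Barcodes

All sets and functions below are definable in the o-minimal structure $\mathbb R_{\exp}$ [Wi]. Compact definable sets, and continuous definable functions on them, can be triangulated. Betti numbers in a definable family are definable, hence measurable, functions of the parameters [Co].

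For a continuous definable function $F$ on a compact polyhedron, the persistence module $s\mapsto H_*(\{F\le s\})$ is thus a finite sum of interval modules. The intervals $[s,s')$, with $s'\le\infty$, are its *bars*. The rank of $H_*(\{F\le s\})\to H_*(\{F\le s'\})$ is the number of bars containing both $s$ and $s'$. Let $N_\delta(F)$ count the bars of length greater than $\delta$. We use two standard facts.

- **Stability** [CEH]. If $\|F-F'\|_\infty\le\delta$, then $N_{2\delta}(F)\le N_0(F')$.
- **Subadditivity.** If $U\to V\to W$ is exact, then $V$ has at most as many bars as $U$ and $W$ together. Indeed, after discretizing, these are graded modules over a polynomial ring in one variable. The number of bars is the minimal number of generators, and over this ring a submodule needs no more generators than the module.

**Lemma 8.** *Let $\sigma$ be a simplex of dimension at most $n$. Let $F=\max_{i\le m}P_i/Q_i$, where $m\le2n$, the $P_i,Q_i$ are polynomials of degree at most $D\ge1$, and $Q_i>0$ on $\sigma$. Then $N_0(F|_\sigma)\le C_nD^n$.*

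*Proof.* For $\varepsilon>0$, let $h(x)$ be the unique $s>F(x)$ with $\prod_i\big(s-P_i(x)/Q_i(x)\big)=\varepsilon$. Then $h$ is analytic near $\sigma$, and $0<h-F\le\varepsilon^{1/m}$.

For a generic small linear form $v$, the function $h+v$ is Morse on the manifold with corners $\sigma$. Each critical point of its restriction to an open face attaches at most one cell [GM]. So the number of these points bounds $N_0(h+v)$.

On a $d$-dimensional face with affine coordinates $y$, put
$$\Phi(y,s)=\prod_i(sQ_i-P_i)-\varepsilon\prod_iQ_i .$$
On the graph of $h$ we have $\Phi=0$, $\partial_s\Phi>0$, and
$$\partial_k\Phi-(\partial_kv)\,\partial_s\Phi=-\partial_s\Phi\cdot\partial_k(h+v).$$
So the critical points give nonsingular solutions of the $d+1$ equations $\Phi=0$ and $\partial_k\Phi=(\partial_kv)\,\partial_s\Phi$. These have degree at most $mD$ in $y$ and at most $m$ in $s$. The bihomogeneous Bézout theorem allows at most $(d+1)m(mD)^d$ such solutions.

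Sum over the faces, let $\varepsilon$ and $v$ tend to $0$, and apply stability. ∎

**Proposition 9.** *Let $F$ be the maximum of a nonempty subset of $\{\pm\rho_1,\dots,\pm\rho_q\}$, restricted to an $n$-simplex $\Delta$. For $0<\delta\le1$ we have $N_\delta(F)\le C_nB(\delta)$. The bars of length at most $\delta$ have total length at most $C_nT^{3n}\sqrt\delta$.*

*Proof.* Apply Proposition 7 with accuracy $\delta/2$. Replacing each $\rho_i$ by $P_i/Q_i$ gives a continuous function $F'$ with $N_\delta(F)\le N_0(F')$.

For a subcomplex $X$, write $N(X)=N_0(F'|_X)$. Mayer–Vietoris and subadditivity give
$$N(X\cup Y)\le N(X)+N(Y)+N(X\cap Y).$$
By Lemma 8, every simplex has $N\le M:=C_n\log^n(T/\delta)$. By induction on $k$, a union of $k$ faces of one simplex has $N\le(2^k-1)M$.

Build $\Delta$ by adding its simplices in order of increasing dimension. Each is attached along its boundary, so it increases $N$ by at most $2^{n+1}M$. This proves the first claim.

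We have $\log^2T\le T$, and $\log^ny\le(2n)^n\sqrt y$ for $y\ge1$. Hence $B(\varepsilon)\le C_nT^{3n}\varepsilon^{-1/2}$. The total length of the short bars is therefore at most
$$\sum_{k\ge0}2^{-k}\delta\,N_{2^{-k-1}\delta}(F)\le C_nT^{3n}\sqrt\delta .\qquad∎$$

## 5. Proofs of Theorems 1 and 2

We may assume that every $f_i$ has terms of both signs, since otherwise all the zero sets are empty. Put $G_i=\log(f_i^+/f_i^-)$. Then $\rho_i=\tanh(G_i/2)$ and $Z(f^\tau)=\{G=\tau\}$. Fix increasing simplices $\Delta_k$ whose interiors exhaust $\mathbb R^n$.

**Proof of Theorem 1(b).** Let $F=\max_i|\rho_i|$. Then $Z(f)=\{F\le0\}$ and $Z_\delta(f)=\{F\le\tanh(\delta/2)\}$, where $\tanh(\delta/2)>\delta/3$. After intersecting both sets with $\Delta_k$, the rank is at most $N_{\delta/3}(F|_{\Delta_k})\le C_nB(\delta)$.

Finitely many classes in $H_*(Z(f))$ are supported in a common $\Delta_k$. If they are independent in $Z_\delta(f)$, they are independent in $Z_\delta(f)\cap\Delta_k$. The bound follows. ∎

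**Proof of Theorem 1(a).** Fix $\Delta=\Delta_k$. For $\kappa\in\{0,\pm1\}^q$ let
$$X_\kappa(\tau)=\{x\in\Delta:\kappa_i(G_i(x)-\tau_i)\le0\text{ for all }i\}.$$
For a compact definable $X$ and a continuous definable $g$, Mayer–Vietoris gives
$$b(X\cap\{g=0\})\le b(X\cap\{g\le0\})+b(X\cap\{g\ge0\})+b(X).$$
Applying this $q$ times,
$$b(Z(f^\tau)\cap\Delta)\le\sum_\kappa b(X_\kappa(\tau)). \tag{5}$$
The term $\kappa=0$ equals $1$.

Let $\kappa\ne0$ and $0<\varepsilon\le1$. Let $E_\kappa$ be the set of $\tau\in\mathbb R^q$ with $b(X_\kappa(\tau))>C_nB(\varepsilon)$, where $C_n$ is the constant of Proposition 9. For fixed $\tau$, that proposition, applied to $f^\tau$, covers the function
$$F=\max_{i:\,\kappa_i\ne0}\kappa_i\tanh\frac{G_i-\tau_i}{2}.$$
We have $X_\kappa(\tau+s\kappa)=\{F\le\tanh(s/2)\}$. So if $\tau+s\kappa\in E_\kappa$, the level $\tanh(s/2)$ lies in a bar of length at most $\varepsilon$. The derivative of $\tanh(s/2)$ exceeds $1/3$ on $[0,1]$. Hence
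$$\big|\{s\in[0,1]:\tau+s\kappa\in E_\kappa\}\big|\le C_nT^{3n}\sqrt\varepsilon .$$
Integrate over $\tau\in[-1,2]^q$. Each translate $[-1,2]^q+s\kappa$ contains $[0,1]^q$, so
$$\big|E_\kappa\cap[0,1]^q\big|\le3^qC_nT^{3n}\sqrt\varepsilon .$$

Choose $\varepsilon=\big(\delta/(C_nT^{3n})\big)^2$, with $C_n$ large enough that these sets have total measure at most $\delta$. Then $\log(T/\varepsilon)\le Cn^2\log(T/\delta)$, so $B(\varepsilon)\le C_nB(\delta)$. By (5), $b(Z(f^\tau)\cap\Delta_k)\le C_nB(\delta)$ outside a set of measure at most $\delta$, with constants independent of $k$.

Finally, $b(Z(f^\tau))\le\liminf_kb(Z(f^\tau)\cap\Delta_k)$. Fatou's lemma, applied to the indicators of the exceptional sets, completes the proof. ∎

**Proof of Theorem 2.** Consider the map that multiplies $c_j$ by $e^s$ only when $c_j<0$. The resulting change of law is the restriction to $\{c_j<0\}$ of the change under unconditional multiplication. So it has total variation at most $K|s|$. By the triangle inequality, the laws of $f$ and $f^\tau$ differ by at most $KT\|\tau\|_\infty$.

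Put $s=\eta/(2KT)$ and $\delta=\eta s^q/2$. By Fubini and Theorem 1(a),
$$\mathbb P\big(b(Z(f))>C_nB(\delta)\big)\le\frac\eta2+s^{-q}\int_{[0,s]^q}\mathbb P\big(b(Z(f^\tau))>C_nB(\delta)\big)\,d\tau\le\eta .$$
Since $\log(T/\delta)\le Cn\log(KT/\eta)$, the tail bound follows.

The tail bound says that $b^{1/n}$ is stochastically dominated by $C_n^{1/n}\,T\log^2T\,(\log(KT)+\zeta)$, where $\zeta$ is a standard exponential variable. As $\|\zeta\|_{np}\le np$, the moment bound follows. ∎

## 6. Gaussian systems

Let $q=n$, and let $c_j$ have variance $v_j$. On each $J_i$ define a probability vector
$$w_j(x)=\frac{v_je^{2\langle a_j,x\rangle}}{\sum_{l\in J_i}v_le^{2\langle a_l,x\rangle}} .$$
Let $V_i(x)$ be the gradient of $f_i/\sqrt{\operatorname{Var}f_i}$. It is a centered Gaussian vector independent of $f_i(x)$. Its covariance $\Sigma_i(x)$ is that of $a_j$ when $j\in J_i$ has law $w(x)$. By Sard's theorem the zeros are almost surely nondegenerate. The Kac–Rice formula [ETT, Section 2] gives
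$$\mathbb E\,\#Z(f)=(2\pi)^{-n/2}\int_{\mathbb R^n}\mathbb E\,\big|\det(V_1(x),\dots,V_n(x))\big|\,dx. \tag{6}$$

The next lemma bounds a standard deviation by a weighted sum of pairwise differences. The weights are chosen so that the resulting integral counts tropical vertices.

**Lemma 10.** *Let $w$ be a positive probability vector on $J$, and let $\zeta_j$ be independent standard exponential variables. Put $h_j=\log(w_j/\zeta_j)$ and $r_j=\#\{l:h_l>h_j\}$. Let $\omega_{lj}=r_j^{-5/4}e^{-(h_l-h_j)/4}$ if $h_l>h_j$, and $\omega_{lj}=0$ otherwise. Then for every $z\in\mathbb R^J$,*
$$\sqrt{\operatorname{Var}_wz}\le50\;\mathbb E\sum_{l,j}\omega_{lj}\,|z_l-z_j| .$$

*Proof.* Write $z-\min z$ as the integral of the indicators of its superlevel sets. The left side is subadditive along this decomposition, and the right side is additive. So we may take $z=1_S$. Passing to the complement, assume $p=w(S)\in(0,\frac12]$. The left side is then at most $\sqrt p$.

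The variables $Y=\min_{j\in S}\zeta_j/w_j$ and $Y'=\min_{l\notin S}\zeta_l/w_l$ are independent exponentials with rates $p$ and $1-p$. We have $1/p\le Y\le2/p$ with probability $e^{-1}-e^{-2}>0.23$. Condition on such a value of $Y$, and note that $Y\ge2$.

Let $r$ count the $l\notin S$ with $\zeta_l/w_l<Y$. Its conditional mean is at most $Y$. The events $Y'\ge Y$, $Y'<1/8$ and $r>8Y$ have probabilities at most $1/e$, $1/8$ and $1/8$. So with probability greater than $0.38$ none of them occurs. In that case the index $j\in S$ attaining $Y$ has $r_j=r\ge1$, and
$$\sum_{l\notin S}\omega_{lj}\ge r^{-1/4}(Y'/Y)^{1/4}\ge(8Y)^{-1/2}\ge\sqrt p/4 .$$
Finally, $0.23\cdot0.38/4>1/50$. ∎

**Proof of Theorem 3.** Take independent standard exponentials $\zeta_j$ for all terms, and put $h_j(x)=2\langle a_j,x\rangle+\log(v_j/\zeta_j)$. Define $r_j(x)$ and $\omega_{lj}(x)$ within each $J_i$ as in Lemma 10. They depend only on differences of the $h_j$. So for all $x,y\in\mathbb R^n$,
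$$\mathbb E\,|\langle V_i(x),y\rangle|\le25\sqrt{2/\pi}\;\mathbb E\sum_{l,j\in J_i}\omega_{lj}(x)\,|\langle\nabla(h_l-h_j),y\rangle| .$$

The determinant is linear in each column, and the random variables for different $i$ are independent. We may therefore apply this inequality to the columns in (6) one at a time. The result is a sum over tuples $\gamma=(l_i,j_i)_{i\le n}$ for which the vectors $\nabla(h_{l_i}-h_{j_i})$ are linearly independent.

In the term $\gamma$, change variables to $u_i=h_{l_i}(x)-h_{j_i}(x)$, and write $x=x_\gamma(u)$. The Jacobian cancels the determinant, leaving
$$\mathbb E\,\#Z(f)\le\Big(\frac{25}{\pi}\Big)^n\,\mathbb E\int_{(0,\infty)^n}e^{-\sum u_i/4}\sum_\gamma\prod_ir_{j_i}(x_\gamma(u))^{-5/4}\,du. \tag{7}$$

Fix the $\zeta_j$. For almost every $u$, no point $x_\gamma(u)$ lies on a hyperplane $h_l=h_j$ with $l\ne j$ in the same $J_i$. Fix such a $u$, and form the lists
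$$A_i=\{h_j\}_{j\in J_i}\cup\{h_j-u_i\}_{j\in J_i}.$$
At $x_\gamma(u)$, the members $h_{j_i}$ and $h_{l_i}-u_i$ of $A_i$ tie. No other member ties with them, and at most $2r_{j_i}$ members are larger.

Keep each member of $A_i$ independently with probability $p_i$. With probability at least $\prod_ip_i^2(1-p_i)^{2r_{j_i}}$, the point $x_\gamma(u)$ is a simple vertex of the sampled lists with exactly these pairs as maximizers. The maximizers determine $\gamma$. Taking expectations in Lemma 5(ii) gives
$$\sum_\gamma\prod_ip_i^2(1-p_i)^{2r_{j_i}}\le\prod_i2p_it_i .$$
Multiply by $\prod p_i^{-7/4}$ and integrate over $[0,1]^n$. The right side becomes $\prod8t_i$. On the left, for $r\ge1$,
$$\int_0^1p^{1/4}(1-p)^{2r}dp\ge\int_0^{1/(2r)}p^{1/4}(1-2rp)\,dp=\frac{16}{45}(2r)^{-5/4}\ge\frac{r^{-5/4}}7 .$$
So the sum over $\gamma$ in (7) is at most $56^n\prod t_i$. The integral over $u$ contributes $4^n$, and $25\cdot4\cdot56/\pi<1800$. ∎

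**Proof of the bound in Theorem 4(a).** All the $\Sigma_i$ now equal one matrix $\Sigma$, so (6) is at most $C_n\int\sqrt{\det\Sigma}\,dx$. For a set $I$ of $n+1$ indices let $D_I=\det\big((1,a_j)\big)_{j\in I}$. By Cauchy–Binet,
$$\sqrt{\det\Sigma}=\Big(\sum_ID_I^2\prod_{j\in I}w_j\Big)^{1/2}\le\sum_I|D_I|\prod_{j\in I}\sqrt{w_j}.$$
This time put $h_j=2\langle a_j,x\rangle+\log v_j$, $r_j=\#\{l:h_l\ge h_j\}$ and $\theta=1/(4\log t)$.

Order $I$ as $\gamma=(j_0,\dots,j_n)$ with $h_{j_0}$ largest, and set $u_k=h_{j_0}-h_{j_k}$, so that $u_0=0$. We have $w_{j_k}\le\min(1/r_{j_k},e^{-u_k})$, $\theta<\frac12$ and $t^{2\theta}<2$. Hence
$$\sqrt{w_{j_k}}\le2\,r_{j_k}^{-1/2-\theta}e^{-\theta u_k}.$$
Changing variables as before, and summing over tuples with $D_I\ne0$,
$$\mathbb E\,\#Z(f)\le C_n\int_{(0,\infty)^n}e^{-\theta\sum u_k}\sum_\gamma\prod_{k=0}^nr_{j_k}(x_\gamma(u))^{-1/2-\theta}\,du .$$

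For generic $u$, form one list with the $n+1$ classes $\{h_j-u_k\}_j$. Keep each member of class $k$ independently with probability $p_k$. Lemma 5(iii) and Jensen's inequality give
$$\sum_\gamma\prod_kp_k(1-p_k)^{r_{j_k}-1}\le2^{n+1}\prod_k\sqrt{p_kt}.$$
Multiply by $\prod p_k^{\theta-3/2}$ and integrate over $[0,1]^{n+1}$. Restricting to $p\le1/(2r)$ shows that
$$\int_0^1p^{\theta-1/2}(1-p)^{r-1}dp\ge\tfrac14\,r^{-1/2-\theta}.$$
So the sum over $\gamma$ in the $u$-integral is at most $(8\sqrt t/\theta)^{n+1}$. The integral over $u$ contributes $\theta^{-n}$. ∎

## 7. Lower bounds

**Theorems 1 and 2.** Let $\varphi(y)=\sum_{k=1}^{2m}(-1)^{k+1}e^{M^ky}$ with $M>1$. For $y<0$ we have $0<\varphi<1$. Put $y_r=-M^{-r-1/2}$ for $0\le r\le2m$. As $M\to\infty$, $\varphi(y_r)$ tends to $1$ for odd $r$ and to $0$ for even $r$. Consider the system
$$\varphi(x_i)=\tfrac12\quad(i<q),\qquad\sum_{i=q}^n\varphi(x_i)=n-q+\tfrac12,$$
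which has $T=2mn+q$ terms.

The points $y_r$ with $r$ even define a grid of $m^n$ boxes. For large $M$, the zero set avoids their boundaries and, by the intermediate value theorem, meets each box. Both properties persist under relative perturbations of size $1/(10T)$, which change each equation by at most $1/5$ on the grid. All these systems have $b\ge m^n$. So the exponent $n$ is optimal for every $q$.

**Theorem 3.** Let $f_i=\sum_{j=1}^{t_i}\xi_{ij}M^{-j^2}e^{jx_i}$, with independent standard Gaussians $\xi_{ij}$. As $M\to\infty$, the $j$th term dominates at $x_i=2j\log M$. So each sign change among the coefficients produces a zero, and $\liminf\mathbb E\,\#Z\ge2^{-n}\prod(t_i-1)$.

**Theorem 4(a).** Take $a_j=(j,j^2,\dots,j^n)$. The upper or the lower hull of the cyclic polytope with vertices $(a_j,j^{n+1})$ has $\Omega_n(t^{\lceil n/2\rceil})$ facets. Choose $v_j=M^{\pm j^{n+1}}$ accordingly.

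As $M\to\infty$, the tropical vertices dual to these facets move apart. Near each one, the normalized system converges to a standard Gaussian system on $n+1$ affinely independent exponents. That system has a nondegenerate zero when the kernel of its coefficient matrix contains a positive vector, which has probability $2^{-n}$. By Fatou's lemma, $\mathbb E\,\#Z=\Omega_n(t^{\lceil n/2\rceil})$ for large $M$.

**Proof of Theorem 4(b).** We use lacunary exponents, as in the univariate example of [JPSZ]. For a large integer $M$, take the $t=m+3$ exponents
$$(0,0),\quad(M^{m+2},0),\quad(0,M^{m+2}),\quad(M^k,M^{m+1-k})\ \ (1\le k\le m).$$
Their convex hull is a triangle. For $1\le i<j\le m$, consider the box parametrized by
$$x=\big(M^{-j}\log y_1,\ M^{i-m-1}\log y_2\big),\qquad y\in(\tfrac14,\tfrac34)^2 .$$
These boxes are disjoint for $M\ge5$.

On this box the $k$th monomial equals $y_1^{M^{k-j}}y_2^{M^{i-k}}$. As $M\to\infty$, it converges in $C^1$ to $y_2$ if $k=i$, to $y_1$ if $k=j$, to $1$ if $i<k<j$, and to $0$ otherwise. The two monomials of degree $M^{m+2}$ tend to $0$. Including the constant term, the limit system is
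$$\sqrt{j-i}\;\xi+y_1\xi'+y_2\xi''=0,$$
where $\xi,\xi',\xi''$ are independent standard Gaussian vectors in $\mathbb R^2$.

The kernel of a Gaussian $2\times3$ matrix is a uniformly distributed line. So $z=y/\sqrt{j-i}$ has density $(2\pi)^{-1}(1+|z|^2)^{-3/2}$. The solution therefore lies in $(\frac14,\frac34)^2$ with probability at least $1/(131(j-i))$. It is almost surely nondegenerate, so it persists for large $M$. By Fatou's lemma,
$$\liminf_{M\to\infty}\mathbb E\,\#Z\ge\frac1{131}\sum_{i<j}\frac1{j-i}=\Omega(t\log t).$$
Bürgisser's conjecture would give at most $\kappa(2,3)\,t$. ∎
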